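\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\tr}{\mathsf T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\val}{val}
\newcommand{\psd}{\rank_{\mathrm{psd}}}

\title{Lower bounds on positive semidefinite rank\\ via low-degree norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The positive semidefinite rank of a nonnegative matrix is at most its nonnegative rank, and it determines the size of semidefinite relaxations. We bound it from below in terms of a linear function of the matrix and an explicit quadratic norm. The bound applies to strictly positive matrices and requires no positivity condition to be checked.

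The norm is a variant of the low-degree likelihood ratio, which is widely used to predict the hardness of random instances. Our bound turns such predictions into unconditional lower bounds for all semidefinite extended formulations. In particular, no relaxation of size $\exp(o(n/\log^2 n))$ improves on the eigenvalue bound for the Sherrington--Kirkpatrick model, and every relaxation of size $n^{o(\log n)}$ estimates the clique number of $G(n,1/2)$ to be at least $n^{1/2-o(1)}$. We also obtain nearly tight bounds for refuting random constraint satisfaction problems, and a bound for coloring sparse random graphs.
\end{abstract}

\section{Introduction}

Let $\Omega$ be a probability space and $X$ a finite set, and regard a function $M:\Omega\times X\to\RR_+$ as a matrix. Its \emph{positive semidefinite (psd) rank} $\psd(M)$ is the least $r$ for which
\[ M(y,x)=\trace(P(y)Q(x)) \]
with $r\times r$ positive semidefinite matrices $P(y)$ and $Q(x)$, where $P$ is measurable. Diagonal factors correspond to nonnegative factorizations, so $\psd(M)\le\rank_+(M)$.

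Suppose that the rows are instances of a maximization problem, that the columns are feasible solutions, and that $M(y,x)$ is the gap between an upper bound for $y$ and the value of $x$. Then $\psd(M)$ is essentially the size of the smallest semidefinite program that proves all these upper bounds \cite{Yan,GPT,LRS}.

\paragraph{Lower bounds on psd rank}
Fawzi and Parrilo \cite{FP} bounded the nonnegative rank using the ratio of a linear function $\langle M,W\rangle$ to a Frobenius norm, where the test matrix $W$ satisfies a copositivity condition. Their bound sees the values of the entries as well as the support. They asked whether such ideas can give lower bounds on psd rank.

Lee, Raghavendra and Steurer \cite{LRS} proved the first superpolynomial bounds on semidefinite lifts of explicit polytopes. Exponential bounds were obtained recently for the matching polytope \cite{OAI} and, by Kothari and Lin \cite{KL}, for approximating constraint satisfaction problems; see also \cite{BI}. The test matrices in \cite{LRS,KL} are built from a known lower bound for the sum-of-squares hierarchy. Their hard instances are copies of one small instance inside a larger set of variables.

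Less is known about random instances. Brown-Cohen and Raghavendra \cite{BR} proved lower bounds for linear programs that refute random constraint satisfaction problems. The semidefinite lower bounds that we know of concern the sum-of-squares hierarchy, and each has its own construction and positivity proof \cite{BHK,KMOW,GJJ}. Yet their thresholds are all predicted by one short calculation. One plants a good solution in a random instance and computes the norm of the low-degree part of the likelihood ratio \cite{HKP,KWB}. It has been conjectured that, for noise-tolerant problems, a bound on this norm implies a sum-of-squares lower bound \cite{HKP,RSS}.

\paragraph{Contribution}
We prove a statement of this kind, for every semidefinite relaxation of a given size.

An instance $y\in\Omega$ consists of independent random variables $y_e$, indexed by some nonempty subsets $e$ of a set $[N]$ of \emph{sites}. Usually the sets $e$ are singletons. For a random graph one may instead take the sites to be the vertices and the sets $e$ to be the pairs. Put $y_V=(y_e)_{e\subseteq V}$ for $V\subseteq[N]$. A function has \emph{degree at most $D$} if it is a sum of functions of $y_V$ with $|V|\le D$. The orthogonal projection of $F\in L^2(\Omega)$ onto these functions is written $F^{\le D}$.

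A \emph{planted model of rate} $\rho\in(0,1)$ consists of the following data:
\begin{itemize}
\item a random pair $(V,x)$, where $x\in X$ and $V$ contains each site independently with probability $\rho$;
\item for each $(V,x)$, a probability density $L_{V,x}\in L^2(\Omega)$ that depends only on $y_V$.
\end{itemize}
Thus a solution $x$ is planted on the sites of $V$, and the other sites carry noise. Define
\begin{equation}\label{eq:def}
\Lambda(M)=\EE\,\big\langle L_{V,x}^{\le D},\,M(\cdot,x)\big\rangle,
\qquad
\Gamma^2=\EE\,\big|\big\langle L_{V,x}^{\le D},\,L_{V,x'}^{\le D}\big\rangle\big|,
\end{equation}
where $x'$ is an independent copy of $x$ given $V$. Without the absolute value, $\Gamma^2$ is the usual squared low-degree norm, conditioned on $V$ and then averaged.

\begin{theorem}\label{thm:main}
For every planted model of rate $\rho$, every integer $D\ge2$ and every bounded nonzero $M:\Omega\times X\to\RR_+$,
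\begin{equation}\label{eq:main}
\psd(M)^2\ \ge\ \frac1\kappa\cdot\frac{-\Lambda(M)}{\Gamma\,\|M\|_\infty}.
\end{equation}
Here $\kappa$ may be taken to be either of the following:
\begin{enumerate}
\item[(i)] $\kappa=C\exp(-cD/\log^2D)$, where $c,C>0$ depend only on $\rho$;
\item[(ii)] $\kappa=C\rho^{D/32}$, provided that $\rho\le\rho_0$ and $D\le\rho^{-1/4}$, where $C,\rho_0>0$ are absolute constants.
\end{enumerate}
\end{theorem}

Nothing depends on $N$ or on the laws of the $y_e$. In (i) the rate can be arbitrarily close to $1$, which allows sharp constants in the applications.

To apply the theorem to optimization, consider an objective $f(y,x)=\theta(y)^\tr\phi(x)$, with $\theta:\Omega\to\RR^s$ and $\phi:X\to\RR^s$. A \emph{relaxation of size $r$} is a set $K\supseteq\phi(X)$ that is an affine image of an affine slice of the cone $\cS^r_+$. Its value on $y$ is
\[ \val_K(y)=\sup_{z\in K}\theta(y)^\tr z. \]
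The \emph{planted value} is $v=\EE\langle L_{V,x},f(\cdot,x)\rangle$.

\begin{theorem}\label{thm:relax}
Suppose that the entries of $\theta$ lie in $L^4$ and have degree at most $D$. Let $b<v$, and put
\[ a=|b|+\|\theta\|_4\max_x|\phi(x)|,\qquad \delta=\frac{v-b}{2\Gamma a}. \]
Then every relaxation $K$ of size $r$ satisfies
\[ \PP(\val_K>b)\ >\ \delta^4/2\qquad\text{or}\qquad r+1\ \ge\ \delta/\sqrt{2\kappa}. \]
\end{theorem}

Concentration of measure usually improves the first alternative to probability $1-o(1)$. We obtain the following consequences.
\begin{itemize}
\item Relaxations of size $\exp(o(n/\log^2n))$ have value at least $2-o(1)$ on the Sherrington--Kirkpatrick model, whose optimum is about $1.526$.
\item The tradeoff between the density of a random constraint satisfaction problem and the size of a sum-of-squares refutation \cite{KMOW,RRS} holds for all relaxations, up to logarithmic factors in the exponent.
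\item Relaxations of size $\exp(o(n/\log^2n))$ cannot certify that a random graph of average degree less than $(q-1)^2$ is far from $q$-colorable.
\item Relaxations of size $n^{o(\log n)}$ cannot certify that $G(n,1/2)$ has no clique of size $n^{1/2-\epsilon}$.
\end{itemize}
To our knowledge none of these was known for general semidefinite relaxations, and the first is new even for the sum-of-squares hierarchy.

The proof relies on an idea of Kothari and Lin \cite[Lemmas 3.3 and 3.7]{KL}. They decompose a noisy psd-valued function on the Boolean cube by repeatedly taking square roots and setting aside the terms of high order. The recursion in Section~\ref{sec:pos}, with its doubling schedule and its thresholds, is theirs. We prove a version for deletion of sites in an arbitrary product space. There are two new steps. First, we test the decomposition against a planted model, for which positivity is automatic and the error is controlled by $\Gamma$. Second, $\Gamma$ gives only $L^2$ control, so the square roots must be approximated in $L^4$. We do this without hypercontractivity in Lemma~\ref{lem:approx}.

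\paragraph{Outline}
Section~\ref{sec:lb} proves the two theorems and explains their relation to pseudo-calibration. Section~\ref{sec:ex} works out the four examples. Appendix~\ref{app} proves the approximation lemma.

\paragraph{Notations}
We write $|\cdot|$ for the Euclidean norm of a vector and the Frobenius norm of a matrix. For scalar, vector or matrix valued functions on $\Omega$, we set $\langle F,G\rangle=\EE_y\trace(F^\tr G)$ and $\|F\|_p=(\EE_y|F|^p)^{1/p}$.

Let $E_V$ denote conditional expectation given $y_V$. Independence gives $E_UE_V=E_{U\cap V}$. Hence every $F\in L^2$ has an orthogonal decomposition
\[ F=\sum_{A\subseteq[N]}F_A,\qquad F_A=\prod_{i\in A}(I-E_{[N]\setminus i})\prod_{i\notin A}E_{[N]\setminus i}\,F. \]
The component $F_A$ depends only on $y_A$. Moreover $E_VF=\sum_{A\subseteq V}F_A$ and $F^{\le D}=\sum_{|A|\le D}F_A$.

\section{The lower bound}\label{sec:lb}

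\subsection{Proof of the lower bound}

We first record how $\Gamma$ is used. Let $Q$ map $X$ into the unit ball of a Euclidean space, and put
\[ W_V=\EE\big[L_{V,x}^{\le D}\,Q(x)\ \big|\ V\big]. \]
This is a function of $y_V$. Expanding the square gives
\begin{equation}\label{eq:W}
\EE\|W_V\|_2^2=\EE\Big[\big\langle L_{V,x}^{\le D},L_{V,x'}^{\le D}\big\rangle\,\trace\big(Q(x)^\tr Q(x')\big)\Big]\le\Gamma^2 .
\end{equation}
Consequently, a matrix of the form $M(y,x)=\trace(P(y)^\tr Q(x))$ satisfies
\begin{equation}\label{eq:triv}
\Lambda(M)=\EE\langle W_V,P\rangle,\qquad |\Lambda(M)|\le\Gamma\|P\|_2 .
\end{equation}
When the factors are positive semidefinite, the lower bound in \eqref{eq:triv} can be improved by an exponential factor.

\begin{proposition}\label{prop:pos}
Let $Q:X\to\cS^r_+$ satisfy $|Q(x)|\le1$, and let $P:\Omega\to\cS^r_+$ satisfy $P\preceq I$. Then, with $\kappa$ as in Theorem~\ref{thm:main},
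\[ \EE\langle W_V,P\rangle\ \ge\ -\kappa\, r\,\Gamma . \]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a psd factorization of $M$ of size $r=\psd(M)$. By minimality $\sum_xQ(x)$ is invertible. We use the standard rescaling of the factors. Choose a probability vector $\pi$ on $X$ that maximizes $\log\det\sum_x\pi_xQ(x)$. Apply a congruence to $Q$, and the inverse transpose congruence to $P$, so that $\sum_x\pi_xQ(x)=I$. The first-order optimality condition for $\pi$ then reads $\trace Q(x)\le r$ for all $x$. Also
\[ \trace P(y)=\sum_x\pi_xM(y,x)\le\|M\|_\infty . \]
Proposition~\ref{prop:pos}, applied to $P/\|M\|_\infty$ and $Q/r$, gives $\Lambda(M)\ge-\kappa r^2\Gamma\|M\|_\infty$.
\end{proof}

\subsection{Proof of approximate positivity}\label{sec:pos}

Two facts are needed. The first is that, for matrix valued $F$,
\begin{equation}\label{eq:orth}
E_U\big[F_AF_{A'}^\tr\big]=0\qquad\text{whenever } A\setminus U\ne A'\setminus U .
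\end{equation}
Indeed, choose a site $i\notin U$ that lies in exactly one of the two sets, say in $A$. Then $F_{A'}$ is a function of $y_{[N]\setminus i}$, while $E_{[N]\setminus i}F_A=0$ and $E_U=E_UE_{[N]\setminus i}$.

The second is the following lemma, proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:approx}
For each $\lambda>1$ there is $w\in(0,1)$, with $w\le4\lambda^{-1/8}$ when $\lambda>2^{16}$, such that the following holds. Let $V\subseteq[N]$, let $B:\Omega\to\RR^{r\times r}$ be bounded with $E_V[BB^\tr]\preceq I$, and put
\[ \cE=\sum_A\lambda^{|A\cap V|}\|B_A\|_2^2 . \]
For every integer $d\ge0$ there is a bounded function $H:\Omega\to\cS^r_+$ of degree at most $2d$ with
\[ \big\|E_V[BB^\tr]-H\big\|_2\le(2\xi+\xi^2)\sqrt r\,\Big(r+\frac{\cE}{1-\lambda^{-1/2}}\Big)^{1/2},\qquad \xi=\frac{w^{d+1}}{1-w}. \]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:pos}]
We use parameters $p=2^k\ge2$, $\sigma,\tau\in(0,1)$ and $\rho'\in(0,1]$, with $\sigma^2\rho'=\rho$. They are chosen at the end. Put
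\[ \ell_i=8\cdot2^i\,i^2\quad(0\le i\le k),\qquad \ell=\ell_k,\qquad \lambda=1+\frac{(1-\sigma)(1-\tau)}{\sigma\rho'} . \]
Generate $V$ by a Markov chain
\[ [N]=V_0\supseteq V_1\supseteq\dots\supseteq V_{2p}\supseteq V . \]
Each of the first $2p$ steps keeps every remaining site independently with probability $\sigma^{1/p}$. The last step keeps it with probability $\rho'$. Define
\[ \eta_t(U)=\sup_P\ -\EE\big[\langle W_V,P\rangle\ \big|\ V_t=U\big],\qquad \eta_t=\EE\,\eta_t(V_t), \]
where the supremum is over functions $P$ of $y_U$ with $0\preceq P\preceq I$. We must bound $\eta_0$. By \eqref{eq:W}, we have $0\le\eta_t\le\sqrt r\,\Gamma$ for all $t$.

Fix $t<p$, condition on $V_t=U$, and let $P$ be admissible for $\eta_t(U)$. Put $F=P^{1/2}$ and $U_i=V_{t+2^i}$ for $0\le i\le k$. Say that $A\subseteq U$ \emph{stops at $i$} if $i$ is the first index with $|A\setminus U_i|>\ell_i$. Let $F^{(i)}$ be the sum of the components $F_A$ for which $A$ stops at $i$. Let $B$ be the sum of those for which $A$ never stops.

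If $A$ stops at $i$, and $A'$ stops later or never, then $A\setminus U_i\ne A'\setminus U_i$. Since $V\subseteq U_i$, equation \eqref{eq:orth} gives
\begin{equation}\label{eq:split}
E_VP=\sum_{i=0}^kE_V\big[F^{(i)}F^{(i)\tr}\big]+E_V\big[BB^\tr\big].
\end{equation}
We pair each term with $W_V$. As $W_V$ is a function of $y_V$, the operator $E_V$ can be inserted or removed in these pairings.

\medskip\noindent\emph{The terms that stop.}
Let $T_i$ be the average of $E_{U_i}[F^{(i)}F^{(i)\tr}]$ over $U_0,\dots,U_{i-1}$, given $U$ and $U_i$. It is a psd-valued function of $y_{U_i}$. We claim that
\begin{equation}\label{eq:q}
T_i\preceq q_iI,\qquad\text{where } q_0=\tfrac14 \text{ and } q_i=e^{-4\cdot2^i}\text{ for } i\ge1 .
\end{equation}
For $i=0$ we have $F^{(0)}=F-E_{U_0}F$. So $T_0$ is a conditional variance, and $T_0\preceq E_{U_0}[(F-I/2)^2]\preceq I/4$.

Let $i\ge1$. Whether $A$ stops at $i$ depends only on $\alpha=A\setminus U_i$. Write $F^\alpha=\sum_{A\setminus U_i=\alpha}F_A$. By \eqref{eq:orth},
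\[ T_i=\sum_\alpha\PP(\alpha\text{ stops at }i\mid U,U_i)\;E_{U_i}\big[F^\alpha F^{\alpha\tr}\big],\qquad \sum_\alpha E_{U_i}\big[F^\alpha F^{\alpha\tr}\big]=E_{U_i}P\preceq I . \]
Stopping at $i$ requires $|\alpha|>\ell_i$ and $|\alpha\setminus U_{i-1}|\le\ell_{i-1}$. Given $U$ and $U_i$, the sites of $\alpha$ lie outside $U_{i-1}$ independently, each with probability $1/(1+\sigma^{2^{i-1}/p})\ge1/2$. By Hoeffding's inequality, the probability of stopping at $i$ is at most
\[ \PP\big(\mathrm{Bin}(\ell_i,\tfrac12)\le\ell_{i-1}\big)\le\exp\Big(-\frac{2(\ell_i/2-\ell_{i-1})^2}{\ell_i}\Big)\le e^{-4\cdot2^i}. \]
The last step uses $\ell_i/2-\ell_{i-1}=4\cdot2^i(2i-1)\ge4\cdot 2^i\,i$. This proves \eqref{eq:q}.

Given $U_i$, the set $V$ is independent of the earlier sets. Therefore
\begin{equation}\label{eq:stop}
\EE\big[\langle W_V,F^{(i)}F^{(i)\tr}\rangle\,\big|\,U\big]=\EE\big[\langle W_V,T_i\rangle\,\big|\,U\big]\ \ge\ -q_i\,\EE\big[\eta_{t+2^i}(U_i)\,\big|\,U\big].
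\end{equation}

\medskip\noindent\emph{The term that never stops.}
By \eqref{eq:split}, $E_V[BB^\tr]\preceq I$. Each site of $U$ lies outside $U_k$ with probability $1-\sigma$. Otherwise it lies in $V$ with probability at most $\rho'$. Hence for each $A\subseteq U$,
\begin{align*}
\EE\big[\lambda^{|A\cap V|}\,\one\{|A\setminus U_k|\le\ell\}\,\big|\,U\big]
&\le\tau^{-\ell}\,\EE\big[\lambda^{|A\cap V|}\tau^{|A\setminus U_k|}\,\big|\,U\big]\\
&\le\tau^{-\ell}\big((1-\sigma)\tau+\sigma(1+\rho'(\lambda-1))\big)^{|A|}=\tau^{-\ell}.
\end{align*}
Since $\|F\|_2^2\le r$, the quantity $\cE$ of Lemma~\ref{lem:approx} satisfies $\EE[\cE\mid U]\le r\tau^{-\ell}$.

Apply the lemma with $d=\lfloor D/2\rfloor$, for each outcome of the chain. The resulting $H$ has degree at most $D$, so the truncation of $L_{V,x}$ has no effect on it:
\[ \langle W_V,H\rangle=\EE\big[\langle L_{V,x},\,\trace(H\,Q(x))\rangle\ \big|\ V\big]\ \ge\ 0 . \]
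Here the expectation is over $x$ only. The inequality holds because $L_{V,x}$ is a true density. By the lemma and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:keep}
\EE\big[\langle W_V,BB^\tr\rangle\,\big|\,U\big]\ \ge\ -r\beta\;\EE\big[\|W_V\|_2^2\,\big|\,U\big]^{1/2},
\qquad \beta=(2\xi+\xi^2)\Big(\frac{2\tau^{-\ell}}{1-\lambda^{-1/2}}\Big)^{1/2}.
\end{equation}

\medskip\noindent\emph{The recursion.}
The right sides of \eqref{eq:stop} and \eqref{eq:keep} do not depend on $P$. Add them, take the supremum over $P$, and average over $U$ using \eqref{eq:W}. This gives
\[ \eta_t\le r\Gamma\beta+\sum_{i=0}^kq_i\,\eta_{t+2^i}\qquad(t<p). \]
We claim that $\eta_t\le r\Gamma(2\beta+e^{t-p})$ for $0\le t\le 2p$. For $t\ge p$ this follows from $\eta_t\le\sqrt r\,\Gamma$. For $t<p$ it follows by downward induction, since $\sum_iq_i<1/2$ and $\sum_iq_ie^{2^i}<1$. In particular,
\[ \eta_0\le r\Gamma\,(2\beta+e^{-p}). \]

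\medskip\noindent\emph{The parameters.}
For (i), take $\sigma=\sqrt\rho$, $\rho'=1$ and $\tau=1/2$. Then $\lambda$ and $w$ depend only on $\rho$, and $\beta=O_\rho(2^{\ell/2}w^{D/2})$. Let $p$ be the largest power of two with
\[ \ell=8p\log_2^2p\le\tfrac D2\log_2(1/w). \]
Then $\beta=O_\rho(w^{D/4})$ and $p=\Omega_\rho(D/\log^2D)$. If there is no such $p\ge2$, then $D=O_\rho(1)$ and the bound $\eta_0\le\sqrt r\,\Gamma$ suffices.

For (ii), take $\sigma=1/2$, $\rho'=4\rho$ and $\tau=1-1/\ell$, and let $p$ be the power of two in $[\rho^{-1/3},2\rho^{-1/3})$. Then $\tau^{-\ell}\le4$ and $\lambda>1/(4\rho\ell)$. For $\rho_0$ small enough we have $\lambda>2^{16}$ and
\[ w\le4(4\rho\ell)^{1/8}\le\rho^{1/16}\le1/2 . \]
Thus $\beta=O(\rho^{D/32})$. Finally $e^{-p}\le\rho^{D/32}$, because $D\le\rho^{-1/4}$ and $\rho$ is small.
\end{proof}

\subsection{Lower bounds for semidefinite relaxations}

We use the following consequence of semidefinite duality \cite{GPT,LRS}. If $K$ is a relaxation of size $r$, and $\val_K\le b$ on an event $\mathcal G$, then
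\begin{equation}\label{eq:slack}
M(y,x)=\one_{\mathcal G}(y)\,\big(b-f(y,x)\big)\qquad\text{satisfies}\qquad\psd(M)\le r+1 .
\end{equation}
The factor $Q(x)$ comes from a preimage of $\phi(x)$, and $P(y)$ from a dual solution. The dual solution can be chosen as a semialgebraic function of $\theta(y)$, so it is measurable.

\begin{proof}[Proof of Theorem~\ref{thm:relax}]
Suppose that $\PP(\val_K>b)\le\delta^4/2$. The function $g(y)=|b|+|\theta(y)|\max_x|\phi(x)|$ satisfies $\|g\|_4\le a$. By Markov's inequality, the event
\[ \mathcal G=\{\val_K\le b,\ g\le2a/\delta\} \]
fails with probability at most $\delta^4$. Let $M$ be as in \eqref{eq:slack}, so that $\|M\|_\infty\le2a/\delta$.

Since $f(\cdot,x)$ has degree at most $D$, we have $\Lambda(b-f)=b-v=-2\delta\Gamma a$. Apply \eqref{eq:triv} separately to $b\one_{\mathcal G^c}$ and to $f\one_{\mathcal G^c}$, and use H\"older's inequality. This gives
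\[ \big|\Lambda\big(\one_{\mathcal G^c}(b-f)\big)\big|\le\Gamma a\,\PP(\mathcal G^c)^{1/4}\le\delta\Gamma a . \]
Hence $\Lambda(M)\le-\delta\Gamma a$, and Theorem~\ref{thm:main} yields $(r+1)^2\ge\delta^2/(2\kappa)$.
\end{proof}

\subsection{Connection with pseudo-calibration}

Let $Q(x)$ be the outer product of the vector of low-degree monomials in $x$ with itself, scaled to have norm at most one. Then $W=\EE\,W_V$ is, up to that scaling, the \emph{pseudo-calibrated} moment matrix introduced in \cite{BHK}. Proving that it is positive semidefinite is the main difficulty in that paper and in many later ones.

In Proposition~\ref{prop:pos}, take $P(y)$ to be the projection onto the negative eigenspace of $W(y)$. Writing $W_-$ for the negative part of $W$, we obtain
\[ \EE_y\trace W_-(y)\le\kappa r\Gamma . \]
So the pseudo-calibrated matrix is positive semidefinite up to a very small error whenever $\Gamma$ is moderate. The same holds for every other choice of $Q$, which is why the result extends beyond the sum-of-squares hierarchy.

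\section{Examples}\label{sec:ex}

Throughout, $\epsilon>0$ is fixed and small, and ``with high probability'' means with probability $1-o(1)$ as $n\to\infty$. The relaxation may depend on $n$ but not on the instance.

In the first three examples the sites are $m$ independent samples $y_1,\dots,y_m$. The solution $x$ is independent of $V$, and $L_{V,x}=\prod_{i\in V}L_x(y_i)$ for a density $L_x$ on one sample. Put $\gamma=\langle L_x,L_{x'}\rangle-1$. The component of $L_{V,x}$ indexed by $A\subseteq V$ is $\prod_{i\in A}(L_x(y_i)-1)$, so
\begin{equation}\label{eq:prod}
\Gamma^2\le\EE\sum_{j\le D}\frac{(m|\gamma|)^j}{j!}.
\end{equation}
We will also use that, for $D\le n$ and $\gamma_0\ge0$,
\begin{equation}\label{eq:crude}
\sum_{j\le D}\frac{(n\gamma_0)^j}{j!}\le\Big(\frac nD\Big)^De^{\gamma_0D}.
\end{equation}
For fixed $\gamma_0$, the right side is at most $e^{\zeta n}$ for any given $\zeta>0$, once $D/n$ is a small enough constant.

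\begin{example}[Sherrington--Kirkpatrick model]
Let $J$ be an $n\times n$ matrix from the Gaussian orthogonal ensemble, scaled so that its limiting spectrum is $[-2,2]$. The maximum of $x^\tr Jx/n$ over $x\in\{\pm1\}^n$ tends to $1.526\ldots$ \cite{Tal}. The largest eigenvalue certifies the upper bound $2+o(1)$. Ghosh et al.\ \cite{GJJ} showed that the sum-of-squares hierarchy does no better at degree $n^{c}$, for a small constant $c$.

\begin{proposition}\label{prop:sk}
There is $c=c(\epsilon)>0$ such that every relaxation $K$ of $\{xx^\tr:x\in\{\pm1\}^n\}$ of size at most $\exp(cn/\log^2n)$ satisfies, with high probability,
\[ \sup_{Z\in K}\trace(JZ)\ge(2-\epsilon)n . \]
\end{proposition}

In particular the sum-of-squares hierarchy needs degree $\Omega(n/\log^3n)$. The planted model below, and the reduction to it, are due to Bandeira, Kunisky and Wein \cite{BKW}.

\begin{proof}
Intersecting $K$ with $\{Z\succeq0:\ Z_{ii}=1\text{ for all }i\}$ adds $n$ to its size and cannot increase its value. So we assume that $K$ lies in this set.

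Fix small constants $\alpha,\eta>0$, and put $m=\lfloor(1-\alpha)n\rfloor$. Let $Y$ be the $n\times m$ matrix with independent standard Gaussian columns $y_i$. Consider $f(y,x)=-|Y^\tr x|^2/n$, which is linear in $xx^\tr$ and has degree $1$. Let $x$ be uniform, put $\rho=1-\eta/2$, and let $L_x$ be the density of $N(0,I-\rho\,xx^\tr/n)$ with respect to $N(0,I)$. The planted value is $v=-m(1-\rho^2)\ge-\eta n$.

With $R=x^\tr x'/n$, a Gaussian integral gives
\[ \gamma=(1-\rho^2R^2)^{-1/2}-1 . \]
Thus $\gamma$ is nonnegative and bounded, and there is a constant $R_0>0$ such that $\gamma\le\rho R^2/2$ for $|R|\le R_0$. This range contributes at most $\EE\, e^{\rho nR^2/2}\le(1-\rho)^{-1/2}$ to \eqref{eq:prod}. The range $|R|>R_0$ has probability at most $2e^{-nR_0^2/2}$. By \eqref{eq:crude} it contributes at most $2$ when $D$ is a small constant times $n$. Hence $\Gamma=O(1)$.

Apply Theorem~\ref{thm:relax} with $b=-2\eta n$ and $\kappa$ as in (i). Here $\delta\ge n^{-O(1)}$, so for $c$ small the first alternative holds. That is, the function
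\[ h(Y)=\inf_{Z\in K}|Z^{1/2}Y|/\sqrt n \]
is less than $\sqrt{2\eta n}$ with probability at least $n^{-O(1)}$. It is $1$-Lipschitz because $Z\preceq nI$. By Gaussian concentration, with high probability some $Z\in K$ satisfies $\trace(YY^\tr Z)\le3\eta n^2$.

With high probability the least singular value of $Y$ is at least $\alpha\sqrt n/3$. The orthogonal projection $\Pi$ onto the column space of $Y$ then satisfies
\[ \trace(\Pi Z)\le27\eta n/\alpha^2 . \]
By rotational invariance, we can couple $J$ and $Y$ so that this space is spanned by the eigenvectors of the $m$ smallest eigenvalues of $J$. For $\alpha$ small, with high probability the other eigenvalues are at least $2-\epsilon/2$, and all eigenvalues are at least $-3$. Then $J\succeq(2-\epsilon/2)I-5\Pi$, and so
\[ \trace(JZ)\ge(2-\epsilon/2)n-135\,\eta n/\alpha^2 . \]
It remains to take $\eta\le\epsilon\alpha^2/270$.
\end{proof}
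\end{example}

\begin{example}[Random constraint satisfaction]\label{ex:csp}
Let $\Psi:\{\pm1\}^k\to\{0,1\}$ be a predicate and let $t\ge3$. Suppose that $\Psi^{-1}(1)$ supports a $(t-1)$-wise uniform distribution $\mu$. For $k$-SAT and $k$-XOR with $k\ge 3$ one can take $t=k$.

A random constraint applies $\Psi$ to $k$ independent uniform literals on $n$ variables. An instance has $m=\Delta n$ independent constraints. The vector $\phi(x)$ lists the values of all $(2n)^k$ possible constraints at $x\in\{\pm1\}^n$, and $f$ counts the satisfied constraints of the instance. For large $\Delta$ the optimum is close to $2^{-k}|\Psi^{-1}(1)|\,m$.

\begin{proposition}
Let $n\le m\le n^{t/2}/\log^tn$, and put $D_0=n/\Delta^{2/(t-2)}$. There is $c=c(\epsilon,k)>0$ such that every relaxation of size at most $\exp(cD_0/\log^2D_0)$ has value at least $(1-\epsilon)m$ with high probability.
\end{proposition}

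\begin{proof}
Note that $D_0\ge\log^2n$, so polynomial factors in the size can be absorbed into $c$. In particular we may assume that $K$ lies in the unit cube.

Let $x$ be uniform, and let $L_x$ be $2^k\mu$ evaluated at the values of the $k$ literals. Put $\rho=1-\epsilon/3$, so that $v\ge\rho m$. With $R=x^\tr x'/n$ and $\mu_T=\EE_{z\sim\mu}\prod_{i\in T}z_i$, we have
\[ \gamma=\sum_{|T|\ge t}\mu_T^2R^{|T|},\qquad\text{so}\qquad|\gamma|\le2^k|R|^t . \]
Khintchine's inequality gives $\EE|R|^{tj}\le(tj/n)^{tj/2}$. By \eqref{eq:prod},
\[ \Gamma^2\le1+\sum_{j=1}^D\Big(2^ke\,t^{t/2}\,\frac{m\,j^{t/2-1}}{n^{t/2}}\Big)^j\le2 \]
when $D$ is a small constant times $D_0$.

Theorem~\ref{thm:relax} now shows that $\val_K>(1-2\epsilon/3)m$ with probability at least $n^{-O(1)}$. Changing one constraint changes $\val_K$ by at most $1$. By the bounded differences inequality, $\val_K\ge(1-2\epsilon/3)m-O(\sqrt{m\log n})$ with high probability.
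\end{proof}

If $\Psi^{-1}(1)$ supports no $t$-wise uniform distribution, then sum-of-squares relaxations of size $\exp(D_0\log^{O(1)}n)$ certify that a constant fraction of the constraints must fail \cite{RRS}. The exponent in the proposition is then optimal up to logarithmic factors.
\end{example}

\begin{example}[Coloring sparse graphs]
Fix $q\ge3$ and $0<d<(q-1)^2$, and let $n$ be a multiple of $q$. Consider a multigraph whose $m=\lfloor dn/2\rfloor$ edges are independent uniform elements of $[n]^2$. For $x\in[q]^n$ put $\phi(x)=(\one\{x_u\ne x_{u'}\})_{u,u'}$, and let $f$ count the properly colored edges. If $q$ is large and $d\ge q^2/2$, a union bound shows that with high probability every coloring leaves at least $m/(2q)$ edges monochromatic.

\begin{proposition}
There is $c=c(\epsilon,q,d)>0$ such that every relaxation of size at most $\exp(cn/\log^2n)$ has value at least $(1-\epsilon)m$ with high probability.
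\end{proposition}

\begin{proof}
Let $x$ be a uniform coloring with color classes of equal size, and put $L_x(u,u')=\frac q{q-1}\one\{x_u\ne x_{u'}\}$. Then $v\ge\rho m$. Let $R_{ij}$ be the fraction of vertices with color $i$ in $x$ and color $j$ in $x'$. Put $\chi=q^2\sum_{i,j}(R_{ij}-q^{-2})^2$. A direct calculation gives $\gamma=\chi/(q-1)^2$.

Let $I(R)$ be the relative entropy of $R$ with respect to the uniform distribution on $[q]^2$. There are $n^{O(1)}$ possible matrices $R$, and each has probability at most $n^{O(1)}e^{-nI(R)}$. As $\chi\to0$ we have $I(R)=(1+o(1))\chi/2$. Since $d<(q-1)^2$, there is therefore $\chi_0>0$ such that $m\gamma\le nI(R)$ whenever $\chi\le\chi_0$. For $\chi>\chi_0$, the entropy $I(R)$ is bounded away from zero and we use \eqref{eq:crude}.

So \eqref{eq:prod} gives $\Gamma\le n^{O(1)}$ when $D$ is a small constant times $n$. The proof ends as in Example~\ref{ex:csp}.
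\end{proof}
\end{example}

\begin{example}[Cliques in random graphs]
For a graph $G$ on $[n]$ and a set $S\subseteq[n]$, let $N_S$ be the number of non-adjacent pairs in $S$. The maximum of $f(G,S)=|S|-N_S$ over $S$ is the clique number of $G$. This objective is linear in $\phi(S)=\one_S\one_S^\tr$, so it can be optimized over any relaxation of the correlation polytope.

The clique number of $G(n,1/2)$ is about $2\log_2n$. The next bound has the same form as the sum-of-squares bound of \cite{BHK}, and we use the same planted model.

\begin{proposition}
Let $0<\epsilon<1/2$. Every relaxation of the correlation polytope of size at most $n^{(\epsilon^2/100)\log_2n}$ has value at least $\frac12n^{1/2-\epsilon}$ on $G(n,1/2)$ with high probability.
\end{proposition}

\begin{proof}
The sites are now the vertices. Let $y_e=1$ if the pair $e$ is an edge and $y_e=-1$ otherwise. For a set $H$ of pairs, $y^H=\prod_{e\in H}y_e$ has degree equal to the number $j(H)$ of vertices covered by $H$.

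Put $\rho=n^{-\epsilon}$, $k=n^{1/2-\epsilon}$ and $D=\lfloor\epsilon\log_2n\rfloor$. Let $S$ contain each vertex of $V$ independently with probability $n^{-1/2}$. Unconditionally, $S$ then contains each vertex independently with probability $k/n$. The density that plants a clique on $S$ is
\[ L_S=\sum_{H\subseteq\binom S2}y^H . \]
The inner product in \eqref{eq:def} counts the sets $H\subseteq\binom{S\cap S'}2$ with $j(H)\le D$. A given vertex lies in $S\cap S'$ with probability $\rho/n$, so for large $n$
\[ \Gamma^2\le1+\sum_{j=2}^D\rho^j2^{j^2/2}\le1+\sum_{j\ge2}n^{-\epsilon j/2}\le2 . \]

Let $\mathcal G=\{\val_K\le k/2\}$, and let $M$ be as in \eqref{eq:slack} with $b=k/2$. Then $\|M\|_\infty\le n^2$, and
\[ \Lambda(M)=\langle\one_{\mathcal G},h\rangle,\qquad h=\EE_S\big[L_S^{\le D}\,(k/2-|S|+N_S)\big]. \]
We estimate the coefficient of $y^H$ in $h$, writing $j=j(H)$. Only sets $S$ that contain the vertices of $H$ contribute, and these have probability $(k/n)^j$.
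\begin{itemize}
\item The term $k/2-|S|$ contributes $-k/2$ if $H$ is empty. It contributes at most $2k(k/n)^j$ in absolute value if $2\le j\le D$, and nothing if $j>D$.
\item We have $N_S=\sum_{e\subseteq S}(1-y_e)/2$. In $L_S^{\le D}(1-y_e)$ the two contributions to $y^H$ cancel unless $|j-D|\le2$. So this term contributes at most $n^2(k/n)^j$ in absolute value, and only for such $j$.
\end{itemize}
There are at most $n^j2^{j^2/2}$ sets $H$ with $j(H)=j$. For $j\le D+2$,
\[ n^j2^{j^2/2}(k/n)^{2j}\le(2n^{-3\epsilon/2})^j . \]
Since $D\to\infty$, Parseval's identity gives $\|h+k/2\|_2=o(k)$. Therefore
\[ -\Lambda(M)\ge\tfrac k2\,\PP(\mathcal G)-o(k). \]
On the other hand, Theorem~\ref{thm:main}(ii) gives $-\Lambda(M)=O\big(r^2n^{2-\epsilon D/32}\big)=o(1)$ for a relaxation of the stated size $r$. Hence $\PP(\mathcal G)\to0$.
\end{proof}
\end{example}

\paragraph{Summary of examples}
None of the examples required a sum-of-squares lower bound or the spectral analysis of a moment matrix. The first and third use a rate close to $1$, so the constants $2$ and $(q-1)^2$ of the low-degree calculation are preserved. The last uses a polynomially small rate, for which Theorem~\ref{thm:main} loses no logarithmic factor.

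\section{Conclusion}

We have shown that a low-degree second moment calculation bounds the psd rank, and hence the size of every semidefinite relaxation that certifies a good bound on random instances.

Three limitations remain. We do not know whether the factor $\log^2D$ in Theorem~\ref{thm:main}(i) is necessary. Removing it would make Proposition~\ref{prop:sk} tight up to the constant in the exponent. Next, $\Gamma$ has an absolute value inside the expectation, so our hypothesis is stronger than the one in the conjectures of \cite{HKP,RSS}, although the difference was harmless in the examples. Finally, the instance enters our relaxations only through the objective. Constraints that depend on the instance can be moved into the objective as penalties, but the bound then weakens as the penalties grow.

\appendix
\section{Proof of Lemma \ref{lem:approx}}\label{app}

Truncating $B$ by degree approximates it in $L^2$, which is not enough to approximate $BB^\tr$ in $L^2$. We use a different linear combination of the low-degree parts of $B$, obtained by analytic continuation in the noise parameter. Related complex-analytic arguments for $L^p$ estimates on the Boolean cube appear in \cite{EI}.

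\begin{proof}
Put
\[ u_j=\sum_{|A\cap V|=j}B_A,\qquad u(z)=\sum_jz^ju_j, \]
so that $u(1)=B$. Fix $y_V$, and regard these functions as elements of the Hilbert space of matrix valued functions of the remaining variables, with norm $|G|_V=(E_V|G|^2)^{1/2}$. All pointwise statements below hold for almost every $y_V$.

\medskip\noindent\emph{Two bounds on $u$.}
Let $0\le z\le1$, and let $S\subseteq V$ contain each site independently with probability $1-z$. Then $u(z)=\EE_S\,E_{[N]\setminus S}B$. By Jensen's inequality,
\[ |u(z)|_V^2\le\EE_S\,E_VE_{[N]\setminus S}|B|^2=\EE_S\,E_{[N]\setminus S}E_V|B|^2\le r . \]
For complex $z$ with $|z|\le\lambda^{1/4}$, the Cauchy--Schwarz inequality gives $|u(z)|_V\le\Theta$, where
\[ \Theta^2=r+\frac1{1-\lambda^{-1/2}}\sum_j\lambda^j|u_j|_V^2 . \]
Note that $\Theta\ge\sqrt r$ and $\EE\,\Theta^2=r+\cE/(1-\lambda^{-1/2})$.

\medskip\noindent\emph{Interpolation.}
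The map $\varphi(\zeta)=(2+\zeta+\zeta^{-1})/4$ sends the unit circle onto $[0,1]$. For $s>1$ it sends the circle of radius $s$ onto an ellipse contained in the disc $|z|\le\varphi(s)$. Choose $s>1$ with $\varphi(s)=\lambda^{1/4}$. Let $\mathcal U$ be the interior of the ellipse that is the image of the circle of radius $\sqrt s$. It contains $[0,1]$.

Apply the three circles theorem to $u\circ\varphi$ on $1\le|\zeta|\le s$, and then the maximum principle to $u$. This gives
\[ |u(z)|_V\le(\sqrt r\,\Theta)^{1/2}\qquad(z\in\mathcal U). \]

Let $\psi$ be the conformal map from the unit disc onto $\mathcal U$ with $\psi(0)=0$ and $\psi'(0)>0$. By symmetry its Taylor coefficients are real, and $w=\psi^{-1}(1)$ lies in $(0,1)$. This number depends only on $\lambda$.

Suppose that $\lambda>2^{16}$. Then $s\ge4\lambda^{1/4}-3\ge3.8\,\lambda^{1/4}$. The ellipse has center $1/2$ and minor semi-axis $(\sqrt s-1/\sqrt s)/4$, so $\mathcal U$ contains the disc $|z|<\lambda^{1/8}/4$. The Schwarz lemma, applied to $\psi^{-1}$ on this disc, gives $w\le4\lambda^{-1/8}$.

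\medskip\noindent\emph{The approximation.}
Expand $u(\psi(\zeta))=\sum_jv_j\zeta^j$. Since $\psi(0)=0$, each $v_j$ is a linear combination of $u_0,\dots,u_j$ with real coefficients that depend only on $\lambda$. Cauchy's estimate gives $|v_j|_V\le(\sqrt r\,\Theta)^{1/2}$. We have $B=\sum_jv_jw^j$. Setting $B'=\sum_{j\le d}v_jw^j$, we obtain
\[ |B-B'|_V\le\xi\,(\sqrt r\,\Theta)^{1/2}. \]

Let $H=E_V[B'B'^\tr]$, which is bounded and positive semidefinite. It is a linear combination of functions $E_V[B_AB_{A'}^\tr]$ with $|A\cap V|\le d$ and $|A'\cap V|\le d$. Each of these depends only on $y_{(A\cup A')\cap V}$, so $H$ has degree at most $2d$. Finally, using $|B|_V\le\sqrt r\le\Theta$,
\[ \big|E_V[BB^\tr]-H\big|\le2|B|_V\,|B-B'|_V+|B-B'|_V^2\le(2\xi+\xi^2)\sqrt r\,\Theta . \]
Taking the $L^2$ norm over $y_V$ proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKW} A.~S. Bandeira, D. Kunisky and A.~S. Wein. Computational hardness of certifying bounds on constrained PCA problems. In \emph{ITCS}, 2020.

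\bibitem{BHK} B. Barak, S. Hopkins, J. Kelner, P.~K. Kothari, A. Moitra and A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. \emph{SIAM J. Comput.}, 48(2), 2019.

\bibitem{BR} J. Brown-Cohen and P. Raghavendra. Extended formulation lower bounds for refuting random CSPs. In \emph{SODA}, 2020.

\bibitem{EI} A. Eskenazis and P. Ivanisvili. Polynomial inequalities on the Hamming cube. \emph{Probab. Theory Related Fields}, 178, 2020.

\bibitem{BI} Exponential lower bounds for linear and semidefinite formulations and their approximations via bounded independence. Preprint, arXiv:2612.35578, 2026.

\bibitem{FP} H. Fawzi and P.~A. Parrilo. Lower bounds on nonnegative rank via nonnegative nuclear norms. \emph{Math. Program.}, 153(1), 2015.

\bibitem{GJJ} M. Ghosh, F.~G. Jeronimo, C. Jones, A. Potechin and G. Rajendran. Sum-of-squares lower bounds for Sherrington--Kirkpatrick via planted affine planes. In \emph{FOCS}, 2020.

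\bibitem{GPT} J. Gouveia, P.~A. Parrilo and R.~R. Thomas. Lifts of convex sets and cone factorizations. \emph{Math. Oper. Res.}, 38(2), 2013.

\bibitem{HKP} S.~B. Hopkins, P.~K. Kothari, A. Potechin, P. Raghavendra, T. Schramm and D. Steurer. The power of sum-of-squares for detecting hidden structures. In \emph{FOCS}, 2017.

\bibitem{KL} P.~K. Kothari and A.~D. Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. Preprint, arXiv:2612.02300, 2026.

\bibitem{KMOW} P.~K. Kothari, R. Mori, R. O'Donnell and D. Witmer. Sum of squares lower bounds for refuting any CSP. In \emph{STOC}, 2017.

\bibitem{KWB} D. Kunisky, A.~S. Wein and A.~S. Bandeira. Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. Preprint, arXiv:1907.11636, 2019.

\bibitem{LRS} J.~R. Lee, P. Raghavendra and D. Steurer. Lower bounds on the size of semidefinite programming relaxations. In \emph{STOC}, 2015.

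\bibitem{OAI} OpenAI. Exponential PSD rank of positively shifted matching matrices. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{RRS} P. Raghavendra, S. Rao and T. Schramm. Strongly refuting random CSPs below the spectral threshold. In \emph{STOC}, 2017.

\bibitem{RSS} P. Raghavendra, T. Schramm and D. Steurer. High dimensional estimation via sum-of-squares proofs. In \emph{Proceedings of the ICM}, 2018.

\bibitem{Tal} M. Talagrand. The Parisi formula. \emph{Ann. of Math.}, 163(1), 2006.

\bibitem{Yan} M. Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{J. Comput. System Sci.}, 43(3), 1991.

\end{thebibliography}

\end{document}
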